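# Stochastic flows for parabolic SPDEs with nonlinear multiplicative noise: existence, and failure at white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when a parabolic SPDE can be solved for all initial data outside a single null set, continuously in the data. Lipschitz coefficients suffice for abstract evolution equations under a spectral condition, whose exponent is sharp for Hilbert–Schmidt noise. They also suffice for the heat equation on the circle with noise slightly smoother than white. For systems of heat equations in any dimension, $C^{1,\beta}$ coefficients suffice under the reinforced Dalang condition, which includes space-time white noise on the circle. The solution is then characterised path by path by a one-parameter rough equation. Finally, we construct a scalar heat equation with Lipschitz coefficients and space-time white noise that has no stochastic flow.

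## 1. Introduction

### 1.1. Known results

In finite dimensions, an Itô equation with Lipschitz coefficients generates a continuous stochastic flow [K]. The proof uses Kolmogorov's continuity theorem, which fails for infinite-dimensional initial data. The conclusion itself can fail for linear equations [DZ, §9.1.2]. Which SPDEs generate a flow is a long-standing question; see the introductions of [HN, EW]. The best results known to us are the following.

* For noise coefficients that are linear in the solution, see [MZZ].
* Gubinelli and Tindel [GT] introduced convolution rough paths. Hesse and Neamţu [HN] obtained random dynamical systems for rough evolution equations with smooth coefficients.
* Shao, Li and Oh [SLO] proved pathwise well-posedness of the *linear* multiplicative heat equation on the circle for noise slightly smoother than white. They regard white noise as beyond one-parameter rough path theory [SLO, Remark 1.4].
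* Regularity structures give local pathwise solutions for white noise [HP]. After the work [CFW] on smoother noise, Esquivel and Weber [EW] constructed a global flow for the Allen–Cahn equation with white noise and $\sigma\in C_b^5$.
* Esquivel and Schwarzfischer [ES] and Sauer and Steele [SS] proved global existence in the full subcritical regime. They use the comparison principle for scalar equations. Their coefficients are bounded, with a number of bounded derivatives that grows as the noise gets rougher.

We know of no general result, positive or negative, for parabolic equations with merely Lipschitz nonlinear noise coefficients, which is the classical setting of [W, DZ].

### 1.2. Setting

Our first equation is the system
$$\partial_tu=\Delta u+b(u)+\sum_{k=1}^{\ell}\sigma_k(u)\,\xi^k,\qquad u_t\in X=C(\mathbb T^d;\mathbb R^n),\tag{1}$$
where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $b,\sigma_k$ are globally Lipschitz. The $\xi^k$ are independent centred Gaussian noises, white in time. Their spatial covariance is a finite signed measure $\Gamma$ such that, for some $\alpha\in(0,1)$,
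$$|\Gamma|(B(0,\rho))\le C\rho^{\,d-2+2\alpha},\qquad 0<\rho\le1.\tag{2}$$
For $\Gamma\ge0$, the existence of such an $\alpha$ is the reinforced form of Dalang's condition [Dal]. Space-time white noise on $\mathbb T$ has $\alpha=\frac12$. Applying $\langle\nabla\rangle^{-\mu}$, $\mu\geq 0$, to white noise gives (2) for every $\alpha\in(0,1)$ with $\alpha<1+\mu-d/2$.

Our second equation is
$$du=(-Au+F(u))\,dt+B(u)\,dW\tag{3}$$
in a separable Hilbert space $X$, where $W$ is a cylindrical Wiener process. The operator $A\ge0$ is self-adjoint with compact resolvent, and its eigenvalues satisfy
$$\#\{j:\lambda_j\le\lambda\}\le C\lambda^{\nu},\qquad\lambda\ge1.$$
With $S_t=e^{-tA}$, we assume for $0<t\le1$ and some $\eta\ge 0$ that
$$\|S_t(B(u)-B(v))\|_{\rm HS}\le Ct^{-\eta}\|u-v\|,\qquad\|S_tB(0)\|_{\rm HS}\le Ct^{-\eta}.$$
We assume the same bounds for $F$ in the norm of $X$, with an exponent $\eta'<1$. Any Lipschitz map $B$ into the Hilbert–Schmidt operators has $\eta=0$.

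We work on the canonical space of the two-sided noise, with filtration $(\mathcal F_t)$ and time shifts $\theta_h$. A **stochastic flow** is a measurable family of maps $\varphi_{s,t}(\omega):X\to X$, $s\le t$, with two properties. First, for each $(s,f)$, the process $t\mapsto\varphi_{s,t}f$ is the Itô mild solution started from $f$ at time $s$. Second, for *every* $\omega$, the map $(s,t,f)\mapsto\varphi_{s,t}f$ is continuous and
$$\varphi_{s,s}={\rm id},\qquad\varphi_{t,t'}\circ\varphi_{s,t}=\varphi_{s,t'},\qquad\varphi_{s,t}(\theta_h\omega)=\varphi_{s+h,t+h}(\omega).$$
In particular, $\varphi_{0,t}$ is a random dynamical system.

The flow is *compact* if, for $s<t$, it maps bounded sets to relatively compact sets. It is *locally $\gamma$-Hölder* if it is $\gamma$-Hölder in $f$, uniformly for $(s,t,f)$ in bounded sets.

### 1.3. New results

**Theorem 1 (Lipschitz coefficients).** *There is a compact stochastic flow, locally $\gamma$-Hölder for every $\gamma<1$, in each of these cases:*

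*(a) equation (3) with $\nu+2\eta<1$;*

*(b) equation (1) with $d=1$ and $\alpha>\frac12$.*

*For $\eta=0$ the exponent in (a) is sharp. If $\sum_j(1+\lambda_j)^{-1}=\infty$, there is a bounded linear $B:X\to{\rm HS}(X)$ for which (3), with $F=0$, has no stochastic flow.*

Part (a) covers arbitrary, possibly nonlocal, Lipschitz Hilbert–Schmidt coefficients when $A$ is the Laplacian on an interval or the bi-Laplacian on $\mathbb T^d$, $d\le3$.

For (1), put $S_t=e^{t\Delta}$, $\xi^0=1$ and $\sigma=(b,\sigma_1,\dots,\sigma_\ell)$, and write
$$G_s(a)(t)=\sum_{k=0}^\ell\int_s^tS_{t-r}\big(a_k(r)\,\xi^k(dr)\big).$$
The Picard iterates are $P^0_{s,t}f=S_{t-s}f$ and $P^{m+1}_{s,t}f=S_{t-s}f+G_s(\sigma(P^m_{s,\cdot}f))(t)$.

**Theorem 2 (systems, all $d$, all $\alpha>0$).** *Assume (2), and assume that the Lipschitz coefficients in (1) have locally $\beta$-Hölder derivatives, for some $\beta\in(0,1]$.*

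*(a) Equation (1) generates a compact, locally Lipschitz stochastic flow.*

*(b) Each $P^m$ has a version continuous in $(s,t,f)$. There is $m=m(\alpha,\beta,d)$ such that the following holds almost surely. For all $s<T$ and $f\in X$, the path $v_t=\varphi_{s,t}f$ is the unique $v\in C([s,T];X)$ with $v_s=f$ and*
$$\|v_{t'}-P^m_{t,t'}v_t\|=o(t'-t)\quad\text{uniformly in }s\le t<t'\le T.\tag{4}$$

For the linear equation, $P^k-P^{k-1}$ is the $k$th driver $\mathbf X^k$ of [GT, SLO], up to the factor $e^{-(t-s)}$ from their mass term. Condition (4) is then the convolution rough equation in the form of Davie [Dav]. So a one-parameter theory does reach space-time white noise, even for nonlinear equations, if one works in $C(\mathbb T)$ and allows finitely many further levels.

White noise is nevertheless a true threshold for Lipschitz coefficients.

**Theorem 3 (no flow at white noise).** *There is a compactly supported Lipschitz function $\sigma:\mathbb R\to\mathbb R$ such that*
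$$\partial_tu=\partial_x^2u+1+\sigma(u)\,\xi,\qquad u_0=f,\tag{5}$$
*with $\xi$ space-time white noise on $\mathbb T$, has no stochastic flow. More precisely, there is a compact subset of $C^\infty(\mathbb T)$ on which, for every small $T>0$, the random field $f\mapsto u^f(T,0)$ has no continuous modification.*

Thus Theorem 1(b) fails at $\alpha=\frac12$, and Theorem 2(a) fails for merely Lipschitz coefficients.

Our method is probabilistic. Unlike regularity structures, it does not treat noise that is coloured in time or give continuity in the noise. We also do not treat superlinear drifts.

The existence proofs use an induction on time scales. A uniform estimate on short intervals shows that the set of all solutions has small metric entropy at a slightly later time. A union bound over an adapted net then gives the uniform estimate on longer intervals. The covering step is modelled on dimension estimates for attractors, as in [Deb].

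## 2. Preliminaries

In both settings, $S_t$ is a strongly continuous contraction semigroup, compact for $t>0$. We write $\|\cdot\|_q$ for the $L^q(\Omega)$ norm and $\|\cdot\|_{q|s}$ for its conditional version given $\mathcal F_s$.

A *solution* from time $s$ may have any $\mathcal F_s$-measurable initial value. The standard contraction argument [W, DZ] gives existence, uniqueness, continuous paths, conditional moments of all orders, and continuity in probability with respect to the initial value. Put $R_{s,t}(u)=u_t-S_{t-s}u_s$, so that
$$R_{s,t'}=S_{t'-t}R_{s,t}+R_{t,t'}.\tag{6}$$

**Lemma 4.** *Assume (2) and let $0<\alpha'<\alpha$. There are $C,q_0$ with the following property. If $\tau\le1$, $q\ge q_0$, $a$ is predictable, and $w>0$ satisfies $w(x)\le w(y)e^{|x-y|/\sqrt\tau}$, then*
$$\Big\|\sup_{s\le t\le s+\tau}\|w\,G_s(a)(t)\|_\infty\Big\|_{q|s}\le C(q\tau^{\alpha'})^{1/2}\sup_{s\le t\le s+\tau,\ x}w(x)\|a(t,x)\|_{q|s}.$$

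*Proof.* We use the factorisation method [DZ]. Let $a_*$ be the last supremum. For $r\le\tau$, the heat kernel satisfies
$$w(x)p_r(x-y)\le Cp_{2r}(x-y)w(y),\qquad \int p_{4r}\,d|\Gamma|\le Cr^{\alpha-1}.$$
Fix $0<\gamma<\alpha/2$. Define $Y(t)$ as $G_s(a)(t)$, but with an extra factor $(t-r)^{-\gamma}$ in the integrand. Burkholder's inequality, with constant $C\sqrt q$, and Minkowski's inequality give
$$w(x)\|Y(t,x)\|_{q|s}\le C\sqrt q\,\tau^{\alpha/2-\gamma}a_*.$$
Now $G_s(a)(t)=c_\gamma\int_s^t(t-r)^{\gamma-1}S_{t-r}Y(r)\,dr$ and $\|wS_rY\|_\infty\le Cr^{-d/(2q)}\|wY\|_{L^q(\mathbb T^d)}$. For large $q$, Hölder's inequality in time gives the bound $C\sqrt q\,\tau^{\alpha/2-d/(2q)}a_*$. ∎

Fix a countable dense set $D\subset X$. Let $\mathcal U$ be the countable family of solutions $u^{s,f}$ started from $f\in D$ at dyadic times $s$. Statements about $\mathcal U$ at a given time refer to the members already started.

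**Lemma 5.** *Suppose there is $\kappa>0$ such that, for all $p$, $s$, $\tau\le1$ and $r\ge1$,*
$$\mathbb P\Big(\exists u\in\mathcal U:\ \|u_s\|\le r,\ \sup_{s\le t\le s+\tau}\|R_{s,t}(u)\|>\tau^\kappa r\Big)\le C_p\tau^p.\tag{7}$$

*(a) Almost surely, for all $r,T$ there is $C<\infty$ such that*
$$\|u^{s,f}_t-S_{t-s}f\|\le C(t-s)^\kappa\tag{8}$$
*whenever $u^{s,f}\in\mathcal U$, $\|f\|\le r$ and $-T\le s\le t\le T$.*

*(b) Suppose also that, almost surely, the maps $f\mapsto u_t^{s,f}$ are uniformly $\gamma$-Hölder on each such range. Then there is a compact, locally $\gamma$-Hölder stochastic flow. It satisfies (8) for real $s$ and all $f\in X$ with $\|f\|\le r$.*

*Proof.* (a) Fix integers $r,T$. Apply (7) to the $j$th dyadic interval of length $2^{-k}$ in $[-T,T]$, with the two radii $2r$ and $2^jr$. By Borel–Cantelli, none of these events occurs for $k\ge k_0(\omega)$. Increase $k_0$ so that $4\sum_{k\ge k_0}2^{-k\kappa}\le1$.

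By continuity we may take $t$ dyadic. Then $[s,t]$ is a finite union of dyadic intervals, with at most two of each length. If $t-s\le2^{-k_0}$, successive use of (6) gives (8) and $\|u_t^{s,f}\|\le2r$. So the solution reaches the grid $2^{-k_0}\mathbb Z$ with norm at most $2r$. By induction, its norm on the $j$th grid interval is at most $2^{j+1}r$. This gives (8) for the remaining $s,t$.

(b) For dyadic $s$, extend $f\mapsto u_t^{s,f}$ by continuity to a map $\varphi_{s,t}$ on $X$. Approximation by $D$-valued variables shows that it gives the solution for every $\mathcal F_s$-measurable initial value. Uniqueness then gives the flow identity at dyadic times.

For dyadic $s<s'\le t$ we have $\varphi_{s,t}f=\varphi_{s',t}(\varphi_{s,s'}f)$. By (8), $\varphi_{s,s'}f\to f$ uniformly as $s'-s\to0$. Set $\varphi_{s,t}={\rm id}$ for $t<s$. Then $s\mapsto\varphi_{s,\cdot}f\in C([-T,T];X)$ is uniformly continuous, so it extends to real $s$. The extension is jointly continuous and keeps the bounds and the flow identity. If $u$ is the solution from $(s,f)$ with $s$ real, then $u_t=\varphi_{s',t}u_{s'}\to\varphi_{s,t}f$ along dyadic $s'\downarrow s$.

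If $E\subset X$ is bounded, then $\varphi_{s,t}E$ lies within $C\tau^\kappa$ of the relatively compact set $S_\tau\varphi_{s,t-\tau}E$. This proves compactness.

It remains to make the shift identity hold for every $\omega$. Set $\varphi_{s,t}=S_{t-s}$ on the exceptional Borel null set, and put $\psi^h_{s,t}(\omega)=\varphi_{s-h,t-h}(\theta_h\omega)$. For each $h$, we have $\psi^h=\varphi$ almost surely. Let $\Omega_1$ be the set where $h\mapsto\psi^h(\omega)$ is constant Lebesgue-a.e. It is shift invariant. Since a flow is determined by countably many values, Fubini's theorem shows that $\Omega_1$ is measurable and has full measure. Redefine $\varphi$ as this constant on $\Omega_1$, and as $S_{t-s}$ elsewhere. The identity $\psi^h_{s,t}(\theta_{h'}\omega)=\psi^{h+h'}_{s+h',t+h'}(\omega)$ finishes the proof. ∎

## 3. Proof of Theorem 1

### 3.1. The two inputs

There are $a,\kappa,\tau_0\in(0,1)$ such that the following hold for $\tau\le\tau_0$, with $q(\tau)=\tau^{-a}$.

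**(E)** The image of the unit ball under $S_\tau$ is covered by $N(\tau)\le\exp(\tau^{2\kappa}q(\tau))$ Borel sets of diameter at most $1/10$.

**(T)** Any two solutions from time $s$ satisfy
$$\Big\|\sup_{s\le t\le s+\tau}\|R_{s,t}(u)-R_{s,t}(v)\|\Big\|_{q(\tau)|s}\le\tau^{2\kappa}\|u_s-v_s\|.$$

In case (a), choose $\nu<a<1-2\eta$. Up to an error $1/40$, the image of the unit ball lies in the unit ball of a space of dimension $C\tau^{-\nu}$. This gives (E) for small $\kappa$. Factorisation and Burkholder's inequality in Hilbert space bound the left side of (T) by
$$C\big(\sqrt{q(\tau)}\,\tau^{1/2-\eta}+\tau^{1-\eta'}\big)\,\Big\|\sup_{s\le t\le s+\tau}\|u_t-v_t\|\Big\|_{q(\tau)|s}.$$
Since $\|u_t-v_t\|\le\|u_s-v_s\|+\|R_{s,t}(u)-R_{s,t}(v)\|$, absorbing the last term gives (T) for small $\kappa$ and $\tau_0$.

In case (b), choose $\frac12<a<\alpha'<\alpha$. The image of the unit ball consists of functions bounded by $1$ with Lipschitz constant $C\tau^{-1/2}$, so $\log N(\tau)\le C\tau^{-1/2}$. Lemma 4 gives (T) in the same way as above.

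The same estimates show that the solution started from $0$ at time $s$ satisfies
$$\Big\|\sup_{s\le t\le s+\tau}\|u_t\|\Big\|_p\le C_p\tau^\kappa.\tag{9}$$

### 3.2. An estimate independent of the number of solutions

Fix a finite family $\mathcal K$ of solutions, and consider only times at which all are defined. We may decrease $\tau_0$, but never in a way that depends on $\mathcal K$. For $K\subset\mathcal K$ and $I=[s,s+\tau]$, put
$$d_s(K)=\max_{u,v\in K}\|u_s-v_s\|,\qquad e_I(K)=\max_{u,v\in K}\sup_{t\in I}\|R_{s,t}(u)-R_{s,t}(v)\|.$$
Both are $0$ if $K$ is empty. By (6), $e_I$ is subadditive over adjacent intervals, and $d_t\le d_s+e_I$ for $t\in I$.

Suppose that $\|e_{[t,t+h]}(K)\|_{q|t}\le\varepsilon d_t(K)$ for all $t\ge s$, where $K$ is $\mathcal F_s$-measurable. Iteration then gives
$$\|e_{[s,s+jh]}(K)\|_{q|s}\le(e^{j\varepsilon}-1)\,d_s(K).\tag{10}$$

Let $Q(\tau)$ be the statement that, for every $s$ and every $\mathcal F_s$-measurable $K\subset\mathcal K$,
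$$\|e_{[s,s+\tau]}(K)\|_{q(\tau)|s}\le\tau^\kappa d_s(K).$$

**Lemma 6.** *Assume $Q(h)$ with $h\le\tau_0$, and let $K$ be $\mathcal F_s$-measurable. For every $j$, there is an $\mathcal F_{s+jh}$-measurable partition of $K$ into $N(h)^j$ possibly empty cells whose largest $d_{s+jh}$-diameter $\Delta$ satisfies $\|\Delta\|_{q(h)|s}\le4^{-j}d_s(K)$.*

*Proof.* Write $q=q(h)$ and start with the single cell $K$. At time $t=s+ih$, the values of a cell $E$ lie in a ball of radius $d_t(E)$. By (E), we can split $E$ in an $\mathcal F_t$-measurable way into $N(h)$ cells $E'$ with
$$d_{t+h}(E')\le\tfrac1{10}d_t(E)+e_{[t,t+h]}(E).$$
For small $\tau_0$, it follows that
$$\mathbb E\Big[\sum_{E'}d_{t+h}(E')^q\,\Big|\,\mathcal F_t\Big]\le N(h)\big(\tfrac1{10}+h^\kappa\big)^qd_t(E)^q\le4^{-q}d_t(E)^q.$$
Sum over the cells and iterate. ∎

**Proposition 7.** *$Q(\tau)$ holds for all $\tau\le\tau_0$.*

*Proof.* Summing (T) over pairs gives the bound $|\mathcal K|^{2/q(\tau)}\tau^{2\kappa}d_s(K)$. So $Q(\tau)$ holds for all $\tau$ below a threshold depending on $|\mathcal K|$. It therefore suffices to prove $Q(\tau)$ assuming $Q(h)$ for all $h\le\tau/2$.

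Let $t\le\tau/2$ and $J=[s+t,s+2t]$. For each $j\ge1$, Lemma 6 with $h=t/j$ gives a partition of $K$ at time $s+t$. For $j=0$, take the trivial partition. The largest diameters $\Delta_j$ satisfy
$$\|\Delta_j\|_{q(\tau)|s}\le2\cdot4^{-j}d_s(K).$$

Choose the first element of each cell as its representative. Link each representative at level $j\ge1$ to the representative of its cell at level $j-1$. These links are $\mathcal F_{s+t}$-measurable, there are at most $N(h)^j$ of them, and each has length at most $\Delta_{j-1}$. By (E), (T) and (10),
$$\Big\|\max_{\text{level-}j\text{ links}}e_J(\text{link})\Big\|_{q(h)|s+t}\le e^{jh^{2\kappa}}\big(e^{jh^{2\kappa}}-1\big)\Delta_{j-1}\le j2^jt^{2\kappa}\Delta_{j-1}.$$

Since $\Delta_j\to0$ and $K$ is finite, every member of $K$ agrees at time $s+t$ with a representative of a high level. By (T), the two agree afterwards. Summing along chains of links gives
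$$\|e_J(K)\|_{q(\tau)|s}\le C\sum_{j\ge1}j2^j4^{-j}\,t^{2\kappa}d_s(K)\le Ct^{2\kappa}d_s(K).$$
Now sum over $t=2^{-k}\tau$, $k\ge1$, using subadditivity and the continuity of paths at $s$. The result is at most $C\tau^{2\kappa}d_s(K)\le\tau^\kappa d_s(K)$. ∎

Apply the proposition to $K=\{u\in\mathcal K:\|u_s\|\le r\}$, where $\mathcal K$ contains the solution started from $0$ at time $s$. Let $\mathcal K$ exhaust $\mathcal U$. Then (9) and Markov's inequality give (7) with exponent $\kappa/2$.

### 3.3. Hölder continuity

Fix $s,r,T,p$ and a large integer $L$, and keep this choice of $K$. Let $D_t$ be the maximum of $\sup_{[s,s+t]}\|u-v\|$ over pairs in $K$ with $\|u_s-v_s\|\le4^{-L}$.

For $t=2^{-k}T$, $k\ge1$, apply Lemma 6 with $j=L+k$ and $h=t/j$. For large $L$ we have $h\le\tau_0$ and $q(h)\ge p$. Enlarge each cell $E$ to the set $E^+$ of members of $K$ within distance $D_t$ of it at time $s+t$. Then $d_{s+t}(E^+)\le\Delta+2D_t$. Each pair under consideration lies in some $E^+$, so
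$$D_{2t}\le D_t+\max_Ee_{[s+t,s+2t]}(E^+).$$

Put $x_k=jh^\kappa$. By (E), $Q(h)$ and (10), the $\|\cdot\|_{q(h)|s+t}$ norm of this maximum is at most $(e^{2x_k}-1)(\Delta+2D_t)$. Hence
$$\|D_{2t}\|_p\le e^{4x_k}\big(\|D_t\|_p+2r\,4^{-L-k}\big).$$
We have $\sum_kx_k\le CL^{1-\kappa}$, and Proposition 7 gives $\limsup_{t\to0}\|D_t\|_p\le4^{-L}$. Therefore
$$\|D_T\|_p\le C\,4^{-L}\exp(CL^{1-\kappa}).$$
By monotone convergence, this also holds for the whole family $\mathcal U$.

Fix $\gamma<1$ and an integer $M>4/\kappa$. Take $p$ large and apply Borel–Cantelli. Almost surely, for all large $L$, we have $D_T\le4^{-\gamma L}$ for every starting time $s\in2^{-ML}\mathbb Z$ in a given bounded interval.

Now take $f,g\in D$ of norm at most $r-1$ with $4^{-L-2}<\|f-g\|\le4^{-L-1}$, and start both at any dyadic time in that interval. For large $L$, (8) shows that until the next grid point the two solutions have norm at most $r$ and stay within $4^{-L}$ of each other. They then stay within $4^{-\gamma L}$ for a further time $T$. The remaining pairs $f,g$ are covered by boundedness. Lemma 5(b) gives the flow.

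### 3.4. Sharpness

Let $(\mathbf e_j)$ be an orthonormal eigenbasis of $A$, and set
$$B(u)h=\big\langle u-\langle u,\mathbf e_1\rangle\mathbf e_1,\,h\big\rangle\,\mathbf e_1.$$
For $j\ge2$, the first coordinate at time $1$ of the solution started from $\mathbf e_j$ is
$$g_j=\int_0^1e^{-\lambda_1(1-t)-\lambda_jt}\,dW^j_t.$$
The $g_j$ are independent centred Gaussians with variance at least $c/(1+\lambda_j)$. So $\sum g_j^2=\infty$ almost surely. A continuous version would almost surely be linear on rational combinations of the $\mathbf e_j$, and hence a bounded linear map. That would force $\sum g_j^2<\infty$. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

For white noise, or for $d\ge2$, the entropy in (E) is too large. We replace it by the entropy in balls slightly larger than the diffusive scale.

### 4.1. The main estimate

For a vector $z=(z',z'')$ split into two blocks, put $[z]=\max(|z'|^\beta,|z''|)$, where $|\cdot|$ is the maximum norm. This gauge is subadditive, and $\sup_x[S_tF]\le\sup_x[F]$.

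**Proposition 8.** *Let $\kappa=\alpha\beta/40$. There are $c,T_0>0$, depending only on $\beta$, the noise and the dimensions, with the following property. Let $T\le T_0$ and $r>0$. Let*
$$z^i_t=S_tz_0^i+G_0(a^i)(t),\qquad i\in K,$$
*be finitely many continuous adapted processes on $[0,T]$. Suppose that, pointwise,*
$$[z_0^i]\le r,\qquad[a^i]\le T^{-\kappa}(r+[z^i]),\qquad[a^i-a^j]\le T^{-\kappa}[z^i-z^j].$$
*Then, with probability at least $1-\exp(-T^{-c})$,*
$$\max_{i\in K}\ \sup_{t\le T,\,x}\,[G_0(a^i)(t,x)]\le T^\kappa r.$$

*Proof.* The dilation $(z',z'')\mapsto(r^{-1/\beta}z',r^{-1}z'')$ reduces the claim to $r=1$. Throughout, $T_0$ is small and independent of $K$. For an interval $I=[s,s+\tau]\subset[0,T]$, put
$$q=\tau^{-\alpha/4},\qquad\delta=\kappa/d,\qquad\rho=\tau^{1/2-\delta},$$
$$R_I^{ij}=R_{s,s+\tau}(z^i-z^j),\qquad d_s(i,j;B)=\sup_B\,[z^i_s-z^j_s].$$
We write $O(\tau^\infty)$ for quantities smaller than every power of $\tau$. If $[F]\le6$ and $t\le\tau$, the values of $F$ outside $B(y,\rho)$ contribute $O(\tau^\infty)$ to $S_tF(y)$.

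**Step 1: one pair.** Let $w(y)=\exp(-\beta\,{\rm dist}(y,B(x,\rho))/\sqrt\tau)$. Apply Lemma 4 with $\alpha'=\alpha/2$. Use the exponent $q$ and weight $w$ for the second block, and the exponent $\beta q$ and weight $w^{1/\beta}$ for the first. Since $\tau^{\alpha\beta/8}T^{-\kappa}\le\tau^{4\kappa}$, we get
$$\Big\|\sup_{I\times\mathbb T^d}w[G_s(a^i-a^j)]\Big\|_{q|s}\le C\tau^{4\kappa}\Big\|\sup_{I\times\mathbb T^d}w[z^i-z^j]\Big\|_{q|s}.$$
These moments are finite, by the growth assumption and stopping. Insert $z_t=S_{t-s}z_s+G_s(a)(t)$ on the right and absorb the second term. The left side is then at most $C\tau^{4\kappa}\sup w[z_s^i-z_s^j]$.

By Markov's inequality, on the event $\{d_s(i,j;\mathbb T^d)\le3\}$, the bound
$$\sup_{B(x,\rho)}[R_I^{ij}]\le\tau^{2\kappa}d_s(i,j;B(x,2\rho))+\tau^5\tag{11}$$
fails with conditional probability at most $e^{-q}$. In the same way, for one fixed index $i_0$,
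$$\mathbb P\big(\sup\,[G_0(a^{i_0})]>T^{2\kappa}\big)\le\exp(-T^{-\alpha/4}).\tag{12}$$

**Step 2: adapted nets.** Call $I=[s,s+\tau]\subset[0,T]$ *admissible* if $\tau=2^{-k}T$ and $s$ is a strictly positive integer multiple of $\tau$. For each such $I$, and each $x$ in a $\rho$-dense grid of at most $C\tau^{-d/2}$ points, define a net $\mathcal N(I,x)\subset K$ as follows.

If $|K|\le e^{q/4}$, take all of $K$. Otherwise run through $K$ in a fixed order. Keep an index if its $d_s(\cdot,\cdot\,;B(x,7\rho))$-distance from all those already kept exceeds $\tau^4$. Stop if $\lfloor e^{q/4}\rfloor$ indices have been kept.

The net is $\mathcal F_s$-measurable. So, outside an event of probability at most
$$\sum_{\tau=2^{-k}T}C\tau^{-1-d}\exp(-\tau^{-\alpha/4}/2),\tag{13}$$
the bound (11) holds for all $I$, all grid points $x$, and all $i,j\in\mathcal N(I,x)$ with $d_s(i,j;\mathbb T^d)\le3$. Fix an outcome outside this event. The rest of the argument is deterministic.

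Let $T_*$ be the first time at which $\max_{i,j}d_t(i,j;\mathbb T^d)=3$, or $T$ if there is none. We claim that for every admissible $I\subset[0,T_*]$, all $i,j\in K$ and all $y$,
$$[R_I^{ij}(y)]\le\tau^{2\kappa}d_s(i,j;B(y,3\rho))+\tau^4.\tag{14}$$
For very short intervals the nets equal $K$, and (14) follows from (11). So fix $I$ and a grid point $x$, and assume (14) for all shorter admissible intervals in $[0,T_*]$.

**Step 3: the net is $\tau^4$-dense.** Fix a power of two $M\ge5/\delta$ and put $h=\tau/(2M)$. For $0\le m\le M$, let
$$s_m=s-\tfrac\tau2+mh,\qquad B_m=B\big(x,(7+3(M-m))\rho\big),\qquad\varepsilon_m=\max(3\tau^{m\delta},\tau^4).$$
The intervals $[s_m,s_{m+1}]$ are admissible because $s\ge\tau$. We construct partitions of $K$ whose cells have $d_{s_m}(\cdot,\cdot\,;B_m)$-diameter at most $\varepsilon_m$. For $m=0$, one cell suffices.

Given a cell at stage $m$, fix $j$ in it. For $i$ in the cell, put
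$$F^i=S_h\big(\mathbf 1_{B_m}(z^i_{s_m}-z^j_{s_m})\big).$$
After the dilation that divides the gauge by $\varepsilon_m$, these functions are bounded by $1$ and have Lipschitz constant $C\tau^{-1/2}$. Record their values to precision $c'\tau^{\delta/\beta}$ on a grid of mesh $c'\tau^{1/2+\delta/\beta}$ in $B_{m+1}$, where $c'$ is a small constant. This grid has at most $C\tau^{-2d\delta/\beta}$ points. So the cell splits into at most $\exp(\tau^{-3d\delta/\beta})$ classes, within each of which $[F^i-F^{i'}]\le\tau^\delta\varepsilon_m/4$ on $B_{m+1}$.

By (14) on $[s_m,s_{m+1}]$, each class has diameter, at time $s_{m+1}$ on $B_{m+1}$, at most
$$\tfrac14\tau^\delta\varepsilon_m+O(\tau^\infty)+h^{2\kappa}\varepsilon_m+h^4\le\varepsilon_{m+1}.$$

At stage $M$ the cells have diameter at most $\tau^4$. Their number is at most $\exp(M\tau^{-3\alpha/40})<\lfloor e^{q/4}\rfloor$. The selection in Step 2 keeps at most one index from each cell, so it does not stop early. Hence every $i\in K$ is within $\tau^4$ of some $\pi i\in\mathcal N(I,x)$, in the distance $d_s(\cdot,\cdot\,;B(x,7\rho))$.

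**Step 4: closing the induction.** Split $I$ into its halves $I'$ and $I''$. Put $d_*=d_s(i,j;B(x,7\rho))$ and $\epsilon=\tau^4/16$. The induction hypothesis gives $[R^{ij}_{I'}]\le\tau^{2\kappa}d_*+\epsilon$ on $B(x,4\rho)$. Consequently
$$d_{s+\tau/2}(i,j;B(x,4\rho))\le2d_*+2\epsilon.$$
Using the hypothesis on $I''$ and (6), we obtain
$$\sup_{B(x,\rho)}[R_I^{ij}]\le3\tau^{2\kappa}d_*+3\epsilon.$$
For the pair $(i,\pi i)$, this is at most $\tau^4/4$. For general $i,j$, pass through $\pi i$ and $\pi j$ and use (11):
$$\sup_{B(x,\rho)}[R_I^{ij}]\le\tfrac12\tau^4+\tau^{2\kappa}\big(d_s(i,j;B(x,2\rho))+2\tau^4\big)+\tau^5.$$
Since $B(x,2\rho)\subset B(y,3\rho)$ for $y\in B(x,\rho)$, this proves (14).

**Step 5: conclusion.** For $t\le T_*$, the interval $(0,t)$ is, up to endpoints, a disjoint union of admissible intervals with at most two of each length. By (6), (14) and continuity,
$$\sup_x\,[G_0(a^i-a^j)(t,x)]\le\sum_{\tau=2^{-k}T}2(3\tau^{2\kappa}+\tau^4)\le CT^{2\kappa}.$$
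The initial diameter is at most $2$, so the diameter never reaches $3$ and $T_*=T$. Combining this with (12) and (13) proves the proposition. ∎

The constants do not depend on $|K|$. So each estimate below, once proved for finite families, extends to countable families. We use the proposition on intervals $[s,s+\tau]$.

### 4.2. The flow

Fix $r\ge1$ and finitely many members of $\mathcal U$. On the $\mathcal F_s$-event $\{\|u_s\|>r\}$, replace $u$ by the solution started from $0$ at time $s$. Proposition 8 with $z=z''=u$ and $a=\sigma(u)$ gives (7). This step uses only that $\sigma$ is Lipschitz.

Next, put $\sigma'(u,v)=\int_0^1D\sigma(v+\lambda(u-v))\,d\lambda$. This function is bounded and locally $\beta$-Hölder. For each pair $u,v$ in our finite family, let
$$Y=(u-v)/\|u_s-v_s\|,$$
with $Y=0$ if $u_s=v_s$. Take $z'=(u,v)$ and $z''=Y$. The corresponding integrand is
$$a=\big(\sigma(u),\ \sigma(v),\ \sigma'(u,v)Y\big).$$

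Switch off all the integrands at the first time that some $\|u_t\|$ reaches $r+1$ or some $\|Y_t\|$ reaches $2$. The resulting processes, indexed by pairs, satisfy $[a^i]\le C_r$ and $[a^i-a^j]\le C_r[z^i-z^j]$. So Proposition 8 applies for $\tau\le\tau_0(r)$. On its good event the stopping never occurs, provided $r\tau^\kappa<1$. Thus, with probability at least $1-\exp(-\tau^{-c})$,
$$\sup_{s\le t\le s+\tau}\|u_t-v_t\|\le(1+r\tau^\kappa)\|u_s-v_s\|\tag{15}$$
for all $u,v\in\mathcal U$ with $\|u_s\|,\|v_s\|\le r$.

By Borel–Cantelli, for all integers $r,T$, (15) holds on all sufficiently short dyadic intervals in $[-T,T]$. By Lemma 5(a), solutions started in a bounded set remain bounded. Split any interval with dyadic endpoints into boundedly many dyadic intervals of one small fixed length, and at most two of each smaller length. Since $\prod_k(1+r2^{-k\kappa})^2<\infty$, (15) gives a uniform Lipschitz bound. Lemma 5(b) proves part (a).

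### 4.3. The pathwise equation

The vector $(u,P^0,\dots,P^m)$ solves a system of the form (1) with initial value $(f,\dots,f)$. Part (a) gives a locally Lipschitz flow $\Phi$ for this system. In particular, it gives continuous versions of the Picard iterates.

On $[s,s+\tau]$, put $Y^k=\tau^{-k\kappa/2}(u-P^k)$. Then
$$Y^0=G_s(\sigma(u)),\qquad Y^{k+1}=G_s\big(\tau^{-\kappa/2}\sigma'(u,P^k)Y^k\big).$$
Take $z'=(u,P^0,\dots,P^m)$ and $z''=(Y^0,\dots,Y^m)$, indexed by finitely many $f$ with $\|f\|\le r$. Switch off the integrands when some $|z'|$ reaches $r+1$ or some $|z''|$ reaches $1$. The hypotheses of Proposition 8 hold for small $\tau$, because $C_r\tau^{-\kappa/2}\le\tau^{-\kappa}$.

Fix $m\ge4/\kappa$. By density and continuity, with probability at least $1-\exp(-\tau^{-c})$,
$$\sup_{\|f\|\le r}\ \sup_{s\le t\le s+\tau}\|\varphi_{s,t}f-P^m_{s,t}f\|\le\tau^2.$$
Fix an integer $M\ge2/\kappa$. Almost surely this bound holds for all small $\tau=2^{-k}$ and all $s\in\tau^M\mathbb Z$ in a bounded interval.

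For arbitrary $s,t$ with $\tau/2<t-s\le\tau$, let $s'$ be the next grid point after $s$, and let $g=S_{s'-s}f$. By (8), $\Phi_{s,s'}(f,\dots,f)$ is within $C\tau^2$ of $(g,\dots,g)$. Since $\Phi$ is locally Lipschitz, we conclude that
$$\|\varphi_{s,t}f-P^m_{s,t}f\|\le C(t-s)^2,\tag{16}$$
uniformly for $(s,t,f)$ in bounded sets.

By (16), every trajectory of $\varphi$ satisfies (4). Conversely, suppose that $v$ satisfies (4). For a partition $(t_i)$ of $[s,t]$,
$$\|v_t-\varphi_{s,t}v_s\|\le\sum_i\|\varphi_{t_{i+1},t}v_{t_{i+1}}-\varphi_{t_i,t}v_{t_i}\|\le C\sum_i\|v_{t_{i+1}}-\varphi_{t_i,t_{i+1}}v_{t_i}\|.$$
By (4) and (16), the right side tends to $0$ with the mesh. This completes the proof of Theorem 2. ∎

## 5. Proof of Theorem 3

To each initial value $f$ we associate a shift of the noise that drives apart the solutions started just above and just below $f$. Each shift is very unlikely. However, the shifts for different $f$ are almost orthogonal, so their mixture has a density that is bounded in $L^2$. This second-moment idea is familiar from Gaussian multiplicative chaos, viewed as a random shift [Sh].

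Notation in this section is independent of Sections 3 and 4.

### 5.1. The construction

**The coefficient.** Put
$$z(t)=\exp(-10t^{-3}),\qquad t_k=k^{-1/3},\qquad J_k=[t_{k+1},t_k]\quad(k\ge1).$$
Then $|J_k|\asymp t_k^4$ and $z(t_k)=e^{-10k}$. Choose $\zeta_k\in[z(t_k),2z(t_k)]$ with $|J_k|/\zeta_k\in2\pi\mathbb N$. Define
$$\sigma_0(u)=\zeta_k\sin\frac{u-t_k}{\zeta_k}\quad(u\in J_k),\qquad\sigma_0=0\ \text{ outside }(0,1].$$
This function is $1$-Lipschitz, and for $0<t\le1$,
$$|\sigma_0(u)|\le Cz(t)\quad\text{whenever }u\le t+t^6.\tag{17}$$
We take $\sigma=\Lambda\sigma_0$ with $\Lambda$ large. For $t\in J_k$ we write $\zeta=\zeta_k$, so that $z(t)\le\zeta\le Cz(t)$.

**The initial data.** Let $\mathcal C$ be the compact subset of $C^\infty(\mathbb T)$ consisting of the functions
$$f(x)=-(1-\cos x)^8\Big(1+\sum_{j\ge1}c_j\cos9jx\Big),\qquad|c_j|\le2^{-j}.$$
Let $\mu$ be the law of $f$ when the $c_j$ are independent and uniform. Every $f\in\mathcal C$ is nonpositive and vanishes to order at least $16$ at $0$. Hence
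$$|S_tf(x)|\le Ct^8,\qquad|\partial_tS_tf(x)|\le Ct^7\qquad(|x|\le t^2).\tag{18}$$
The Fourier coefficient of $f$ at frequency $9j$ is a fixed nonzero multiple of $c_j$.

**The shifts.** Let $T$ be small and let $\tau=t_{k_0}<T$. Call $t\in J_k\cap[\tau,T]$ a *gap time* if it lies within $t_k^5$ of an endpoint of $J_k$. Put
$$Q=\{(t,x):\ \tau\le t\le T,\ t\text{ is not a gap time},\ |x|\le0.9\,t^2\}.$$
With $c_*=(0.19)^3/4$, define
$$V=\frac{96}{c_*}\,t^{-4}\mathbf 1_Q,\qquad\Theta_f=\frac{t+S_tf-t_k}{\zeta_k}\quad(t\in J_k),\qquad h_f=\Lambda^{-1}V\cos\Theta_f.$$
Let $Z_f=\exp(\xi(h_f)-\frac12\|h_f\|_{L^2}^2)$ and $\mathbb P^f=Z_f\mathbb P$. Under $\mathbb P^f$, the field $\tilde\xi=\xi-h_f$ is a space-time white noise.

We use two inequalities. Integration by parts gives, for an interval $J$ and $F\in C^1(J)$,
$$\Big|\int_Je^{2it/\zeta}F(t)\,dt\Big|\le\zeta\Big(\sup_J|F|+\int_J|F'|\Big).\tag{19}$$
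The Turán–Nazarov inequality [N] states that, for a trigonometric polynomial $P$ of degree at most $n$ and a set $E\subset\mathbb T$ of positive measure,
$$\|P\|_\infty\le(C/|E|)^{2n}\sup_E|P|,\tag{20}$$
where $C$ is an absolute constant.

### 5.2. The shifts are almost orthogonal

**Lemma 9.** *If $\Lambda$ is large enough, then $\iint\exp\langle h_f,h_g\rangle_{L^2}\,\mu(df)\mu(dg)$ is bounded uniformly in $\tau$ and $T$.*

*Proof.* We have
$$\langle h_f,h_g\rangle=C\Lambda^{-2}\iint_Qt^{-8}\big(\cos(\Theta_f+\Theta_g)+\cos(\Theta_f-\Theta_g)\big)\,dx\,dt.$$
For fixed $x$, the set of $t\in J_k$ with $(t,x)\in Q$ is an interval. By (18) and (19), the first term integrates over it to $O(t_k^3)$. The total contribution of the first term to the integral is therefore at most $C\sum_kt_k^5<\infty$.

For the second term, write $L=t^{-3}$. Call $t$ *good* if
$$|c_j(f)-c_j(g)|\ge e^{-L}\quad\text{for some }j\le t^{-2}/9.$$
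If $t$ is good, so is every smaller time. Let $t_*$ be the supremum of the good times. Then
$$(\mu\otimes\mu)(t_*<t)\le\prod_{j\le t^{-2}/9}2^je^{-L}\le C\exp(-ct^{-5}).\tag{21}$$

Let $t$ be good and put $v=S_t(f-g)$, so that $\Theta_f-\Theta_g=v/\zeta$. The derivative $v'$ has a Fourier coefficient of size at least $ce^{-2L}$, at a frequency at most $t^{-2}$. It differs from its Fourier truncation at degree $n=\lceil3t^{-2}\rceil$ by at most $Ce^{-9L}$. By (20), the set $E=\{|v'|\le e^{-3L}\}$ has measure at most
$$C(Ce^{-L})^{1/(2n)}\le Ce^{-c/t}.$$

Let $x\notin E$, and recall that $\zeta\asymp e^{-10L}$ and $|v''|\le C$. On $[x,x+e^{-6L}]$, the phase $v/\zeta$ is within $Ce^{-2L}$ of an affine function whose slope has size at least $ce^{7L}$. So the average of $\cos(v/\zeta)$ over this interval is $O(e^{-L})$. Replacing $\cos(v/\zeta)$ by this moving average changes its integral over any interval by $O(e^{-6L})$. Hence
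$$\Big|\int_{|x|\le0.9t^2}\cos(v/\zeta)\,dx\Big|\le Ce^{-c/t}.$$

The good times therefore contribute a bounded amount. The other times contribute at most $C\int_{t_*}^1t^{-6}\,dt$. Thus
$$\langle h_f,h_g\rangle\le C\Lambda^{-2}(1+t_*^{-5}),$$
and (21) proves the lemma. ∎

Fix such a $\Lambda$.

### 5.3. The shifts separate solutions

**Lemma 10.** *Let $T$ be small enough. For every $\tau=t_{k_0}<T$ and $f\in\mathcal C$, the solutions $u^\pm$ of (5) started from $f\pm z(\tau)$ satisfy*
$$\mathbb P^f\big(u^+(T,0)-u^-(T,0)\ge z(T)\big)\ge\tfrac12.$$

*Proof.* All constants below are independent of $\tau$, $T$ and $f$. Write $\Theta=\Theta_f$, $\bar t=\max(t,\tau)$ and $\mathcal GF(t)=\int_0^tS_{t-r}F(r)\,dr$. Put $U=u^+-t-S_tf$. We show that $U(T,0)\ge z(T)/2$ with $\mathbb P^f$-probability at least $3/4$.

**Step 1: the remaining noise is small.** Let $\varrho$ be the first time at which $\|U_t\|_\infty=\bar t^{\,6}$. Let $M$ be the stochastic convolution of $\sigma(u^+)\mathbf 1_{t\le\varrho}$ with respect to $\tilde\xi$. Up to time $\varrho$,
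$$U=z(\tau)+M+\mathcal G\big(V\cos\Theta\;\sigma_0(u^+)\big).\tag{22}$$
Since $f\le0$, (17) gives $|\sigma_0(u^+)|\le Cz(\bar t)$ up to that time.

Split $[0,T]$ into $[0,\tau]$ and the intervals $J_k\cap[\tau,T]$. Apply Lemma 4 on each, with $\alpha'=2/5$ and a large fixed $q$. The contribution to $M$ from the interval $J_k$ exceeds $t_k^{1/8}z(t_k)$ with probability at most $Ct_k^{3q/40}$. The same holds for $[0,\tau]$, with $k=k_0$. For small $T$, these probabilities sum to at most $1/4$. Since $z(t_k)$ is geometric in $k$, with probability at least $3/4$,
$$\|M_t\|_\infty\le C\bar t^{\,1/8}z(\bar t)\qquad\text{for all }t\le T.\tag{23}$$

We work on this event. The last term in (22) is at most $C\int_0^tr^{-4}z(r)\,dr\le Cz(t)$. So $\|U_t\|_\infty\le Cz(\bar t)<\bar t^{\,6}$, and therefore $\varrho>T$.

By (18) and the definition of gap times, $u^+(t,x)\in J_k$ whenever $(t,x)\in Q$ and $t\in J_k$. The forcing in (22) is therefore $\mathcal D(U)$, where
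$$\mathcal D(y)=V\zeta\cos\Theta\,\sin(\Theta+y/\zeta)=\tfrac12V\zeta\big(\sin(y/\zeta)+\sin(2\Theta+y/\zeta)\big).$$
This function is $V$-Lipschitz in $y$.

**Step 2: a barrier.** Let $\psi(t,x)=z(t)(1-x^2/t^4)_+^3$. With $y=x/t^2$ and $p=(1-y^2)_+$,
$$(\partial_t-\partial_x^2)\psi=t^{-4}z\,\big(30p^3+12t^3y^2p^2+6p^2-24y^2p\big).$$
The bracket is at most $48$, and it is nonpositive for $|y|\ge0.9$. So on $[\tau,T]$,
$$(\partial_t-\partial_x^2)\psi\le\tfrac12c_*Vz+48t^{-4}z\,\mathbf 1_{\rm gap}.\tag{24}$$
On $Q$ we have $4c_*z\le\psi\le\zeta$. Hence
$$\tfrac12V\zeta\sin(\psi/\zeta)\ge c_*Vz.\tag{25}$$

Define the deterministic corrector
$$N=\mathcal G\Big(\tfrac12V\zeta\sin(2\Theta+\psi/\zeta)-48t^{-4}z\,\mathbf 1_{\rm gap}\Big).$$
We claim that
$$\|N_t\|_\infty\le Ct\,z(t).\tag{26}$$
The gaps contribute at most $C\sum_{t_{k+1}\le t}t_k\zeta_k\le Ctz(t)$. The oscillatory term, integrated over the times $[t-t^5,t]$, also contributes at most $Ctz(t)$.

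For earlier times, the heat kernel is bounded by $Ct^{-5/2}$ and its time derivative by $Ct^{-15/2}$. On $Q$, within $J_k$, the time derivative of the phase $2\Theta+\psi/\zeta$ is
$$2/\zeta_k+O(t_k^7/\zeta_k+t_k^{-4}).$$
For a fixed spatial integration variable, (19) therefore bounds the contribution of $J_k$ by
$$Ct^{-5/2}t_k^7\zeta_k+Ct_k^{-C}\zeta_k^2\le Ct_k\zeta_k,$$
where we used $t\ge t_{k+1}$. Integrating in space and summing over $k$ proves (26).

**Step 3: comparison.** For small $T$, (23) and (26) give $|M|+|N|\le c_*z/2$ on $[\tau,T]$. By (24) and (25),
$$(\partial_t-\partial_x^2)(\psi+N)\le\mathcal D(\psi)-\tfrac12c_*Vz\le\mathcal D(\psi+N+M).$$
On the other hand, $Y=U-M$ solves $(\partial_t-\partial_x^2)Y=\mathcal D(Y+M)$, with
$$Y(\tau)=z(\tau)\ge\psi(\tau)+N(\tau).$$
The nonlinearity is bounded and Lipschitz on $[\tau,T]$. The deterministic comparison principle gives $Y\ge\psi+N$. Hence $U(T,0)\ge z(T)/2$.

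The function $-(u^--t-S_tf)$ satisfies the same kind of equation, with $\Theta$ replaced by $-\Theta$. The same argument bounds it below by $z(T)/2$ at $(T,0)$, with probability at least $3/4$. Adding the two bounds proves the lemma. ∎

### 5.4. Conclusion

Suppose that $f\mapsto u^f(T,0)$ has a continuous modification $\Phi$ on the compact set $\mathcal C+[-1,1]$. Let
$$E_\tau=\Big\{\sup_{f\in\mathcal C}\big|\Phi(f+z(\tau))-\Phi(f-z(\tau))\big|\ge z(T)\Big\}.$$
By uniform continuity, $\mathbb P(E_\tau)\to0$ as $\tau=t_{k_0}\to0$.

Lemma 10 gives $\mathbb E[Z_f\mathbf 1_{E_\tau}]\ge\frac12$ for every $f\in\mathcal C$. Also $\mathbb E[Z_fZ_g]=\exp\langle h_f,h_g\rangle$. By the Cauchy–Schwarz inequality and Lemma 9,
$$\frac14\le\Big(\mathbb E\Big[\mathbf 1_{E_\tau}\int Z_f\,\mu(df)\Big]\Big)^2\le\mathbb P(E_\tau)\iint e^{\langle h_f,h_g\rangle}\mu(df)\mu(dg)\le C\,\mathbb P(E_\tau).$$
This contradiction proves Theorem 3. ∎

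The bound (8) holds for equation (5), by the first paragraph of Section 4.2. So the flow fails to exist through a loss of continuity, and not through blow-up.
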